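\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\zht}{\widehat{0}}
\newcommand{\oht}{\widehat{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Kalai's cascade conjecture does not hold in dimension 13}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an $n$-point set $X\subset\R^d$, let $T_r(X)$ be the set of points that lie
in the convex hulls of $r$ pairwise disjoint subsets of $X$. Kalai's cascade
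conjecture from 1974 asserts that $\sum_{r=1}^{n}\dim T_r(X)\ge 0$, where
$\dim\emptyset=-1$. We disprove it with $117$ points in $\R^{13}$, obtained from
the projective plane of order $3$. In higher dimensions we find $n$-point sets
for which the sum is at most $-\lfloor n/117\rfloor$. In the other direction, we
prove that the sum is never smaller than $-n/2$.
\end{abstract}

\section{Introduction}
\label{s:intro}

Our starting point is Tverberg's partition theorem.

\begin{theorem}[Tverberg \cite{Tverberg66}]
\label{t:tverberg}
Every set of $(r-1)(d+1)+1$ points in $\R^d$ contains $r$ pairwise disjoint
subsets whose convex hulls have a point in common.
\end{theorem}

For a finite set $X\subset\R^d$ and $r\ge 1$, the set of {\it $r$-Tverberg
points} of $X$ is
$$
T_r(X)=\bigcup\big(\conv X_1\cap\cdots\cap\conv X_r\big),
$$
where the union is over all choices of pairwise disjoint
$X_1,\ldots,X_r\subset X$. This is a finite union of polytopes. Its dimension is
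the largest dimension of one of them, with the convention $\dim\emptyset=-1$.
Define the {\it cascade sum} of $X$ by
$$
\sigma(X)=\sum_{r=1}^{|X|}\dim T_r(X).
$$
In 1974 Kalai proposed the following strengthening of Theorem~\ref{t:tverberg}.

\begin{conjecture}[The cascade conjecture; see \cite{Kalai00,BK22}]
\label{c:cascade}
Every finite set $X\subset\R^d$ satisfies $\sigma(X)\ge 0$. Equivalently,
\begin{equation}
\label{e:cascade}
\sum_{r\ge 1}\big(1+\dim T_r(X)\big)\ge |X|.
\end{equation}
\end{conjecture}

If $T_r(X)$ is empty, then the left-hand side of (\ref{e:cascade}) is at most
$(r-1)(d+1)$, so the conjecture contains Theorem~\ref{t:tverberg}. We show that
the conjecture is false.

\begin{theorem}
\label{t:main}
For every $k\ge 1$ there is a set $X$ of $117k$ points in $\R^{13k}$ with
$\sigma(X)\le -k$. For every $n\ge 117$ there is an $n$-point set $X$, in a space
of suitable dimension, with $\sigma(X)\le-\lfloor n/117\rfloor$.
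\end{theorem}

The example for $k=1$ is easy to write down. It consists of the $104$ points
$i\,e_c$, where $1\le i\le 8$ and $e_c$ is one of the $13$ standard basis
vectors, together with the $13$ cyclic shifts of
\begin{equation}
\label{e:shift}
-(0,0,1,0,1,1,1,1,1,0,1,1,1).
\end{equation}
We will see that $\dim T_9\le 2$, that $T_{10}\subset\{0\}$, and that
$T_{11}=\emptyset$. Hence
$$\sigma(X)\le 8\cdot 13+2+0-107=-1.$$

Our second result says that (\ref{e:cascade}) is nevertheless true up to a factor
of $2$, in all dimensions.

\begin{theorem}
\label{t:lb}
Every finite set $X\subset\R^d$ satisfies
$\sum_{r\ge 1}\big(1+\dim T_r(X)\big)\ge |X|/2$, that is,
$\sigma(X)\ge-|X|/2$.
\end{theorem}

Thus the smallest cascade sum of an $n$-point set is $-\Theta(n)$.

\paragraph{Background and earlier work.}
Conjecture~\ref{c:cascade} is discussed in the surveys \cite{BS18,BK22}. For
sufficiently generic sets it follows from a theorem of Reay~\cite{Reay68}. For
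$0\le t\le d$, this theorem splits $(r-1)(d+1)+t+1$ points in strong general
position into $r$ parts whose convex hulls meet in dimension at least $t$. See
Roudneff~\cite{Roudneff01} for results under weaker assumptions. For degenerate
sets the conjecture predicts a trade-off: if one of the sets $T_r(X)$ is
unexpectedly thin, then the loss is recovered at deeper levels.

The planar case was proved by Kadari in an unpublished thesis, as reported in
\cite{Kalai00,BK22}. Schnider~\cite{Schnider23} proved the analogous inequality
in which $T_r(X)$ is replaced by the larger set of points of Tukey depth at least
$r$. Recently Sober\'on~\cite{Soberon26} confirmed the conjecture for sets with
$\dim T_2(X)=0$, and obtained topological analogues of one of its consequences.
We know of no earlier lower bound for the left-hand side of (\ref{e:cascade})
that is linear in $|X|$ with a constant independent of $d$.

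\paragraph{An outline of the proofs.}
The idea behind Theorem~\ref{t:main} comes from the work of B\'ar\'any, Meshulam,
Nevo and Tancer~\cite{BMNT18} on Pach's selection theorem. They map a simplex to
Euclidean space through the order complex of a finite lattice $L$. The rank of
$L$ controls the dimension, and an intersection problem becomes a counting problem
in the graph $G_L$ of atoms versus coatoms. They then take $L$ to be a lattice of
subspaces over a finite field. We follow the same plan with the same lattices.
Their map is not affine, however, so we need a different geometric realization
of $L$.

Suppose that every coatom of $L$ lies above all but $r$ of the atoms. We give each
coatom a coordinate axis, and place $r-1$ points on its positive half. Each atom
becomes a point with coordinate $-1$ at the coatoms that are not above it, and $0$
at the others. The set $T_r$ is then covered by linear images of the cone over the
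order complex of $L-\{\oht\}$. So its dimension is at most the rank of $L$, and
this is exactly the dimension that the conjecture requires. But the support of an
$r$-Tverberg point must also satisfy a coloring condition in $G_L$. In the
projective plane of order $3$, whose lattice has rank $3$, no three lines satisfy
this condition. A link between colorings and Tverberg partitions of sparse vectors
was observed earlier by Onn, for edge colorings of cubic graphs; see \cite{BK22}.

For Theorem~\ref{t:lb} we split $X$ into affinely independent sets. We reserve $r$
of them to make the parts thick, and use $r-1$ others to make the parts meet.

Section~\ref{s:lattice} states a bound for general lattices,
Theorem~\ref{t:lattice}, and derives Theorem~\ref{t:main} from it. That bound is
proved in Section~\ref{s:config}. Section~\ref{s:lb}, which is independent of the
other two, contains the proof of Theorem~\ref{t:lb}.

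\paragraph{Remaining questions.}
We do not settle Kalai's weaker conjecture, in which $\dim T_r(X)$ is replaced by
$\dim\conv T_r(X)$. Nor do we settle the special case $T_3(X)=\emptyset$ of
Conjecture~\ref{c:cascade}, or the dimensions $3\le d\le 12$. It would also be
interesting to know whether $\sigma(X)$ is bounded from below when $d$ is fixed.

\section{Finite Lattices and Cascade Sums}
\label{s:lattice}

A {\it geometric lattice} is the lattice of flats of a finite simple matroid; see
\cite{Oxley11} for background. The lattice of linear subspaces of $\FF_q^s$ is an
example of rank $s$. A product of geometric lattices is geometric, and its rank is
the sum of the ranks of the factors.

Let $L$ be a geometric lattice of rank $s\ge 2$, with least element $\zht$ and
greatest element $\oht$. Write $A$ for its set of {\it atoms}, the elements of
rank $1$, and $C$ for its set of {\it coatoms}, the elements of rank $s-1$. For
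$x\in L$ and $c\in C$ put
$$
C_x=\{c'\in C: x\le c'\},\qquad D_c=\{a\in A: a\not\le c\}.
$$
Thus $D_c$ is the set of non-neighbors of $c$ in the bipartite graph $G_L$ that
joins each atom to the coatoms above it. We will use two standard properties of
geometric lattices.
\begin{itemize}
\item[(G1)] Any set of at most $s-1$ atoms lies below a common coatom.
\item[(G2)] If $a$ and $a'$ are distinct atoms, then $C_a\ne C_{a'}$.
\end{itemize}

Call $L$ {\it $r$-uniform} if $|D_c|=r$ for all $c\in C$. In this case a set
$Z\subset C$ is {\it rainbow} if there is a coloring
$\chi:A\to\{1,\ldots,r\}$ that is injective on $D_c$ for every $c\in Z$. Subsets
of rainbow sets are rainbow. Let $\mu(L)$ be the largest size of a rainbow set.
The next result bounds a cascade sum by comparing $\mu(L)$ with the rank of $L$.

\begin{theorem}
\label{t:lattice}
Let $L$ be an $r$-uniform geometric lattice of rank $s\ge 2$ with $|A|\ge r+s$.
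Then there is a set $X_L\subset\R^{C}$ of $|A|+(r-1)|C|$ points such that
$$
\sigma(X_L)\le\mu(L)-s.
$$
\end{theorem}

\noindent
We prove Theorem~\ref{t:lattice} in Section~\ref{s:config}.

\begin{proof}[\bf Proof of Theorem~\ref{t:main}]
Let $P$ be the lattice of linear subspaces of $\FF_3^3$. Its atoms and coatoms are
the $13$ points and the $13$ lines of the projective plane of order $3$. Every
line contains $4$ points, so $P$ is $9$-uniform.

We claim that $\mu(P)\le 2$. Suppose that $c_1,c_2,c_3$ are distinct lines, and
that a coloring $\chi$ is injective on each of $D_{c_1},D_{c_2},D_{c_3}$. Let $Q$
be the set of points that lie on at most one of the three lines. Two distinct
lines share exactly one point, so
$$
|Q|\ge 13-3=10.
$$
Any two points of $Q$ together meet at most two of the three lines. They therefore
belong to a common set $D_{c_i}$, and receive different colors. Hence $\chi$ uses
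at least $10$ colors, and $\{c_1,c_2,c_3\}$ is not rainbow.

Now let $L=P^k$, a geometric lattice of rank $s=3k$. An atom of $L$ has a point in
one factor and $\zht$ in the others. A coatom has a line in one factor and $\oht$
in the others. Thus $|A|=|C|=13k$. For a coatom $c$, the set $D_c$ consists of the
$9$ points of the same factor that are not on the corresponding line. It follows
that $L$ is $9$-uniform, and that a rainbow set contains at most two coatoms from
each factor. So $\mu(L)\le 2k$. Since $13k\ge 9+3k$, Theorem~\ref{t:lattice}
applies. It gives a set of $13k+8\cdot 13k=117k$ points in $\R^{13k}$ with
$$
\sigma(X_L)\le 2k-3k=-k.
$$

For general $n$, take $k=\lfloor n/117\rfloor$ and add the missing points one at a
time, each outside the affine hull of the current set $X$. Such a step raises
$\dim T_1$ by one. It leaves $T_j$ unchanged for $j\ge 2$. Indeed, one of the $j$
parts avoids the new point, so the common point lies in $\aff X$, and the new point
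has coefficient zero. The sum also acquires one more term equal to $-1$. Hence
$\sigma$ does not change.
\end{proof}

\section{Point Configurations of Finite Lattices}
\label{s:config}

This section is devoted to Theorem~\ref{t:lattice}. Fix an $r$-uniform geometric
lattice $L$ of rank $s\ge 2$, and let $\{e_c:c\in C\}$ be the standard basis of
$\R^C$. For an atom $a$ define
$$
p_a=-\sum_{c\in C-C_a}e_c,
$$
and let
$$
X_L=\{p_a:a\in A\}\cup\{i\,e_c: c\in C,\ 1\le i\le r-1\}.
$$
We call the points $i\,e_c$ {\it axis points}. By (G2) the points $p_a$ are
distinct, and none of them has a positive coordinate. Therefore
\begin{equation}
\label{e:size}
|X_L|=|A|+(r-1)|C|.
\end{equation}
The projective plane of order $3$ can be described by indexing both points and
lines by $\Z_{13}$, with $a$ on $c$ when $c-a\in\{0,1,3,9\}$. With this labeling
the points $p_a$ are the cyclic shifts of (\ref{e:shift}).

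The following proposition controls the Tverberg points of $X_L$ from level $r$
onwards.

\begin{proposition}
\label{p:main}
The set $X_L$ has the following properties.
\begin{itemize}
\item[(i)] $\dim T_r(X_L)\le\mu(L)$.
\item[(ii)] $T_j(X_L)\subset\{0\}$ for all $j>r$.
\item[(iii)] $0\notin T_j(X_L)$ for all $j>|A|-s$.
\end{itemize}
\end{proposition}

\noindent
We begin by examining one coordinate at a time.

\begin{claim}
\label{c:signs}
Let $j\ge r$, let $X_1,\ldots,X_j\subset X_L$ be pairwise disjoint, and let
$u\in\conv X_1\cap\cdots\cap\conv X_j$. Then $u_c\le 0$ for every $c\in C$. If
$u_c<0$, then $j=r$ and every $X_i$ contains exactly one of the points $p_a$ with
$a\in D_c$.
\end{claim}

\begin{proof}[\bf Proof]
If $u_c>0$, then each $X_i$ contains a point with positive $c$-coordinate. This is
impossible, since $X_L$ has only $r-1$ such points. If $u_c<0$, then each $X_i$
contains a point with negative $c$-coordinate. The points of $X_L$ with this
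property are the $r$ points $p_a$ with $a\in D_c$. Hence $j=r$, and each $X_i$
contains exactly one of them.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p:main}]
(i) Let $u\in T_r(X_L)$, and let $X_1,\ldots,X_r$ be pairwise disjoint sets whose
convex hulls contain $u$. Put $\chi(a)=i$ if $p_a\in X_i$, and color the remaining
atoms arbitrarily. By Claim~\ref{c:signs}, $\chi$ is injective on $D_c$ whenever
$u_c\ne 0$. So the support of $u$ is rainbow. Thus $T_r(X_L)$ is contained in a
finite union of coordinate subspaces of dimension at most $\mu(L)$.

\smallskip
(ii) For $j>r$, Claim~\ref{c:signs} excludes both $u_c>0$ and $u_c<0$.

\smallskip
(iii) Suppose that $j\ge|A|-s+1$, and that $X_1,\ldots,X_j$ are pairwise disjoint
sets whose convex hulls contain the origin. For each $i$ fix a convex combination
of $X_i$ that equals $0$. Every axis point has positive coordinate sum, so this
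combination gives positive weight to some point $p_{a_i}\in X_i$. The atoms
$a_1,\ldots,a_j$ are distinct, and at most $s-1$ atoms are not among them. By (G1)
these remaining atoms lie below a common coatom $c$. Consequently
$$
D_c\subset\{a_1,\ldots,a_j\}.
$$
Consider any of the $r$ indices $i$ with $a_i\in D_c$. The point $p_{a_i}$ has
negative $c$-coordinate and positive weight, so $X_i$ must also contain a point
with positive $c$-coordinate. There are only $r-1$ such points, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t:lattice}]
Put $n=|X_L|$ and $\nu=|A|-s$. By assumption $\nu\ge r$.
Proposition~\ref{p:main} and the trivial bound $\dim T_j(X_L)\le|C|$ give
$$
\dim T_j(X_L)\le
\begin{cases}
|C| & \text{if } 1\le j\le r-1,\\
\mu(L) & \text{if } j=r,\\
0 & \text{if } r<j\le\nu,\\
-1 & \text{if } \nu<j\le n.
\end{cases}
$$
The last line uses both (ii) and (iii). By (\ref{e:size}) we have
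$n-\nu=(r-1)|C|+s$. Summing over $j$, we obtain
$$
\sigma(X_L)\le(r-1)|C|+\mu(L)-(n-\nu)=\mu(L)-s. \qedhere
$$
\end{proof}

\noindent
{\bf Remark:} The order complex used in \cite{BMNT18} appears in $X_L$ as follows.
Let $u\in T_r(X_L)$ have support $Z$. Fix convex combinations representing $u$ in
$r$ disjoint parts, and let $\lambda_a$ be the weight of $p_a$, with $\lambda_a=0$
if $p_a$ is unused. For $c\in Z$, one of the parts contains no point $i\,e_c$, so
Claim~\ref{c:signs} gives $-u_c=\min_{a\in D_c}\lambda_a$. Hence
$$
-u=\int_0^\infty\mathbf{1}_{Z\cap C_{x(t)}}\,dt,
\qquad\text{where}\quad x(t)=\bigvee\{a\in A:\lambda_a<t\}.
$$
The elements $x(t)$ form a chain. So $T_r(X_L)$ is covered by finitely many linear
images of the cone over the order complex of $L-\{\oht\}$, and
$\dim T_r(X_L)\le s$. Every lattice in Theorem~\ref{t:lattice} therefore satisfies
$\sigma(X_L)\le 0$. The rainbow condition is what makes the inequality strict in
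our examples.

\section{The Lower Bound}
\label{s:lb}

Theorem~\ref{t:lb} follows from two results on matroid partitions and a covering
property of cones. We start with the matroids. Let $M$ be a loopless matroid on a
finite set $X$, with rank function $\rk$. For $k\ge 0$ let $\rk_k$ be the largest
size of a union of $k$ independent sets, and for $k\ge 1$ put
$\rho_k=\rk_k-\rk_{k-1}$. Note that $\sum_{k\ge 1}\rho_k=|X|$.

\begin{theorem}[Matroid union theorem of Edmonds and Nash-Williams; see
\cite{Oxley11}]
\label{t:union}
For every $k\ge 1$,
$$
\rk_k=\min_{F\subset X}\big(|X-F|+k\rk(F)\big).
$$
\end{theorem}

\begin{theorem}[Dias da Silva \cite{Dias90}]
\label{t:dias}
We have $\rho_1\ge\rho_2\ge\cdots$, and $X$ can be partitioned into independent
sets $I_1,I_2,\ldots$ with $|I_k|=\rho_k$ for all $k$.
\end{theorem}

The next claim says that $r-1$ bases suffice to bring any $r$ vectors to a common
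value. Its proof uses Sarkaria's tensor construction \cite{Sarkaria92} in the form
given by B\'ar\'any and Onn \cite{BO97}, and a wall-crossing argument that is
standard for balanced fans in tropical geometry (see \cite{MS15}).

\begin{claim}
\label{c:cover}
Let $r\ge 2$, let $B_1,\ldots,B_{r-1}$ be pairwise disjoint bases of a real vector
space $V$ of finite positive dimension, and let $b_1,\ldots,b_r\in V$. Then there
are a partition of $B=B_1\cup\cdots\cup B_{r-1}$ into possibly empty sets
$P_1,\ldots,P_r$ and numbers $\lambda_v\ge 0$, $v\in B$, such that the $r$ vectors
$$
b_j+\sum_{v\in P_j}\lambda_v v\qquad(1\le j\le r)
$$
are all equal.
\end{claim}

\begin{proof}[\bf Proof]
Let $w_1,\ldots,w_{r-1}$ be a basis of $W=\R^{r-1}$, and put
$w_r=-(w_1+\cdots+w_{r-1})$. For $u_1,\ldots,u_r\in V$ we have
\begin{equation}
\label{e:tensor}
\sum_{j=1}^r u_j\otimes w_j=0\quad\Longleftrightarrow\quad u_1=\cdots=u_r.
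\end{equation}
Let $N=|B|=\dim(V\otimes W)$. Call a map $\chi:B\to\{1,\ldots,r\}$ {\it regular}
if the $N$ vectors $v\otimes w_{\chi(v)}$ form a basis of $V\otimes W$, and in
that case let $K_\chi$ be the cone they generate. The map that sends each $B_j$ to
$j$ is regular. Hence the union $U$ of the cones $K_\chi$ is a closed set with
nonempty interior. We will show that $U=V\otimes W$.

Let $S$ be the union of the subspaces spanned by at most $N-2$ vectors of the form
$v\otimes w_j$ with $v\in B$. (If $N=1$, then $S=\emptyset$.) These finitely many
subspaces have codimension at least $2$, so the complement of $S$ is connected and
dense. It therefore suffices to prove that every $y\in U-S$ is an interior point
of $U$.

Write $y=\sum_{v\in B}\lambda_v\,v\otimes w_{\chi(v)}$ with $\chi$ regular and all
$\lambda_v\ge 0$. Since $y\notin S$, at most one coefficient vanishes. If none
does, then $y$ is an interior point of $K_\chi$. Otherwise let $\lambda_z=0$, and
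let $h$ be the linear functional with $h(z\otimes w_{\chi(z)})=1$ that vanishes on
the other $N-1$ generators of $K_\chi$. As $w_1+\cdots+w_r=0$, there is a $j$ with
$h(z\otimes w_j)<0$. Changing the value of $\chi$ at $z$ to $j$ gives another
regular map $\chi'$. The cones $K_\chi$ and $K_{\chi'}$ lie on opposite sides of a
common facet, and $y$ is in the relative interior of this facet. So
$K_\chi\cup K_{\chi'}$ contains a neighborhood of $y$.

Thus $U=V\otimes W$. In particular $-\sum_j b_j\otimes w_j$ belongs to some cone
$K_\chi$. The claim now follows from (\ref{e:tensor}), with $P_j=\chi^{-1}(j)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t:lb}]
Identify $\R^d$ with the hyperplane $x_{d+1}=1$ in $\R^{d+1}$, and let $M$ be the
matroid of linear independence on $X$. It has no loops. We will prove that for
every $r\ge 1$
\begin{equation}
\label{e:level}
1+\dim T_r(X)\ge\rho_{2r-1}.
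\end{equation}
This is enough, because the sequence $\rho_k$ is non-increasing and so
$$
\rho_1+\rho_3+\rho_5+\cdots\ge\frac12\sum_{k\ge 1}\rho_k=\frac{|X|}{2}.
$$

Inequality (\ref{e:level}) is clear if $r=1$ or $\rho_{2r-1}=0$. Assume then that
$r\ge 2$ and $\rho_{2r-1}>0$, and put $k=2r-2$. Let $I_1,I_2,\ldots$ be the
partition from Theorem~\ref{t:dias}, and let $F$ attain the minimum in
Theorem~\ref{t:union}. Then
$$
|X-F|+k\rk(F)=|I_1\cup\cdots\cup I_k|
\le|X-F|+\sum_{i=1}^k|I_i\cap F|\le|X-F|+k\rk(F),
$$
so both inequalities are equalities. The first equality shows that
$X-F\subset I_1\cup\cdots\cup I_k$, and hence that $I_{2r-1}\subset F$. The second
shows that each of the sets $B_i=I_i\cap F$, $1\le i\le 2r-2$, is a basis of the
nonzero space $V=\lin F$.

Define
$$
R_j=B_{r-1+j}\quad(1\le j\le r-1),\qquad R_r=I_{2r-1},
\qquad b_j=\sum_{v\in R_j}v\quad(1\le j\le r).
$$
Apply Claim~\ref{c:cover} to $B_1,\ldots,B_{r-1}$ and $b_1,\ldots,b_r$, and let $u$
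be the resulting common vector. The sets $X_j=R_j\cup P_j$ are pairwise disjoint.
For each $j$, the vector $u$ is a nonnegative combination of $X_j$ in which every
element of $R_j$ has coefficient $1$. Therefore $\cone X_j$ contains a neighborhood
of $u$ in $u+\lin R_j$. For $j<r$ we have $\lin R_j=V\supset\lin R_r$. It follows
that
$$
K=\cone X_1\cap\cdots\cap\cone X_r
$$
contains a neighborhood of $u$ in $u+\lin R_r$, and so
$\dim K\ge|R_r|=\rho_{2r-1}$. Finally, every nonzero vector of $K$ has positive
last coordinate. Thus $K$ is the cone over the polytope
$\conv X_1\cap\cdots\cap\conv X_r\subset T_r(X)$, which has dimension $\dim K-1$.
This proves (\ref{e:level}).
\end{proof}

\noindent
{\bf Remark:} For $r\ge 2$, the index $2r-1$ in (\ref{e:level}) cannot be replaced
by $2r-3$. Let $d\ge 2r-3$, and let $X$ consist of $r-1$ points on each of the $2d$
open coordinate half-axes of $\R^d$. Counting signs as in Claim~\ref{c:signs} gives
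$T_r(X)\subset\{0\}$. Now choose $2r-3$ disjoint sets, each with one point from
every axis, and add to the $i$-th set the unused point of the $i$-th axis. This
produces $2r-3$ disjoint affine bases, so $\rho_{2r-3}=d+1$.

\end{document}
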